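\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Bor}{\mathrm{Bor}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\KG}{\mathrm{KG}}

\title{The Poljak--R\"odl function is bounded by four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f(n)$ be the smallest chromatic number of a product $G\times H$ of two finite graphs of chromatic number at least $n$. The weak Hedetniemi conjecture predicts that $f(n)$ tends to infinity. In this paper we disprove the conjecture and show that $f(n)=4$ for all $n\geq 4$. Using transfers for cyclic groups whose order is a product of two primes, we also construct any given number of graphs of chromatic number at least $n$, on $2^{O(n^2)}$ vertices, whose pairwise products are $5$-colourable. Finally, we determine all finite graphs that receive homomorphisms from products of two graphs of arbitrarily large chromatic number, and we decide which Kneser graphs are multiplicative.
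\end{abstract}
\maketitle

\section{Introduction}
Let $G$ and $H$ be finite graphs. Their product $G\times H$ has vertex set $V(G)\times V(H)$, and $(g,h)$ is adjacent to $(g',h')$ when $gg'$ is an edge of $G$ and $hh'$ is an edge of $H$. A colouring of either factor pulls back to the product, so $\chi(G\times H)\leq\min\{\chi(G),\chi(H)\}$. Hedetniemi \cite{Hed} conjectured in 1966 that equality always holds. El-Zahar and Sauer \cite{ES} proved this when the minimum is at most $4$, and Shitov \cite{Shitov} found the first counterexamples in 2019. The following function, introduced in \cite{PR}, measures how badly equality can fail.

\begin{definition}\rm The \emph{Poljak--R\"odl function} is
\[ f(n)=\min\{\chi(G\times H)\mid G,H \mbox{ finite graphs with } \chi(G)\geq n \mbox{ and } \chi(H)\geq n\}. \]
\end{definition}

The assertion that $f(n)\to\infty$ is known as the \emph{weak Hedetniemi conjecture}. Poljak and R\"odl showed that $f$ is either unbounded or at most $16$, and the constant was later lowered to $9$ (see \cite{Poljak}, \cite{ZhuSurvey}). After Shitov's work, Tardif and Zhu \cite{TZ} proved that $n-f(n)\to\infty$, He and Wigderson \cite{HW} that $\limsup f(n)/n<1$, and Zhu \cite{ZhuPR} that $\limsup f(n)/n\leq 1/2$. The last of these is the best asymptotic upper bound known to us. A parallel search for counterexamples with few colours (see \cite{Tardif14}, \cite{WrochnaSmall}) ended with Tardif's theorem \cite{Tardif5} that $f(5)=4$. Our main result determines $f$ completely (see Theorem \ref{th: four}).

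\begin{theorem}\label{intro: four} For every $n\geq 1$, one has $f(n)=\min\{n,4\}$. In particular, the weak Hedetniemi conjecture is false.
\end{theorem}

Our starting point is an idea from the theory of classifying spaces. B\'arcenas, Degrijse and Patchkoria \cite{BDP} show that cells which are needed in every classifying space for proper actions can become redundant once transfer maps are allowed. In their example \cite[Section 6]{BDP}, the top cells are split off by transfers among proper subgroups of a finite group whose order is not a prime power. We apply this kind of cancellation to graphs. A highly connected space with a free action of $\Z/p$ yields a graph of large chromatic number. The product of two such graphs, for different primes $p$ and $q$, is governed by an action of $\Z/pq$. For this group, transfers cancel the top cell of a $3$-sphere, and the cancellation is realized by an actual map, due to Conner and Floyd \cite{CF}. The product can therefore be compressed into $S^3$, where five colours suffice. This already disproves the conjecture, in the following strong form (see Theorem \ref{th: five}).

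\begin{theorem}\label{intro: five} For every $k\geq 2$ there is a constant $C$ with the following property. For every $n\geq 1$ there are graphs $G_1,\ldots,G_k$, each with at most $2^{Cn^2}$ vertices, such that $\chi(G_i)\geq n$ for all $i$ and $\chi(G_i\times G_j)\leq 5$ for all $i\neq j$.
\end{theorem}

The number of vertices has to be at least exponential in $n$ (see Remark \ref{rem: size}). Equivariant topology was connected to Hedetniemi's conjecture earlier, for instance by Matsushita \cite{Matsushita} and Wrochna \cite{WrochnaInv}, and for general finite groups by Bui and Daneshpajouh \cite{BD}. In those papers the same group acts on both factors.

To save the fifth colour we replace one of the two finite cyclic symmetries by a shift, and sums over finite orbits by a sum along the shift. This second construction is logically independent of the first and produces much larger graphs. It also lets us replace the complete graph $K_4$ by other targets. Below, $B(K)$ is the box complex of $K$ and $\Bor(2,\delta)$ is the Borsuk graph on the $2$-sphere. Both are recalled in Section 2.

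\begin{theorem}\label{intro: targets} For a finite graph $K$ with $r$ vertices, the following are equivalent.
\begin{itemize}
\item[-] For every $n$ there are finite graphs $G,H$ of chromatic number at least $n$ and a homomorphism $G\times H\to K$.
\item[-] Such graphs exist for $n=2r^2+1$.
\item[-] There is a $\Z/2$-equivariant map $S^2\to B(K)$.
\item[-] There is a homomorphism $\Bor(2,\delta)\to K$ for some $\delta>0$.
\end{itemize}
\end{theorem}

A graph $K$ is called \emph{multiplicative} if a product of two finite graphs maps to $K$ only when one of the factors does. No graph satisfying the conditions above is multiplicative. In the last section we illustrate this with the Kneser graphs.

\section{Borsuk graphs and box complexes}
Throughout the paper, graphs are undirected and have no loops, and maps between spaces are continuous. A homomorphism $G\to K$ is a map of vertex sets that takes edges to edges. If one exists, then $\chi(G)\leq\chi(K)$. We refer to \cite{Matousek} for background on the standard material in this section.

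For $d\geq 1$ and $0<\delta\leq 2$, the \emph{Borsuk graph} $\Bor(d,\delta)$ is the infinite graph whose vertices are the points of the unit sphere $S^d\subset\R^{d+1}$, with $x$ adjacent to $x'$ when $|x+x'|<\delta$.

\begin{lemma}\label{lem: borsuk} The graph $\Bor(d,\delta)$ has a finite subgraph of chromatic number at least $d+2$. If $\delta\leq 2/(d+1)$, then $\Bor(d,\delta)$ is $(d+2)$-colourable.
\end{lemma}
\begin{proof} If $S^d$ is partitioned into $d+1$ sets, then by the Lyusternik--Shnirel'man theorem the closure of one of them contains an antipodal pair. That set contains an edge. Hence $\chi(\Bor(d,\delta))\geq d+2$, and the de Bruijn--Erd\H{o}s compactness theorem provides the finite subgraph.

Let $v_0,\ldots,v_{d+1}\in S^d$ be the vertices of a regular simplex. This simplex contains the ball of radius $1/(d+1)$ about the origin. We can therefore colour each $x\in S^d$ by an index $i$ with $\langle x,v_i\rangle\geq 1/(d+1)$. Two points of the same colour satisfy $|x+x'|\geq 2/(d+1)$.
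\end{proof}

We will also need Dold's generalization of the Borsuk--Ulam theorem.

\begin{theorem}[\cite{Dold}]\label{th: dold} Let $A$ be a non-trivial finite group. There is no equivariant map from an $s$-connected $A$-space to a finite free $A$-complex of dimension at most $s$.
\end{theorem}

Now let $K$ be a finite graph. Its \emph{box complex} $B(K)$, also written $\mathrm{Hom}(K_2,K)$, is the space of pairs $(\mu,\nu)$ of probability measures on $V(K)$ such that every vertex in the support of $\mu$ is adjacent to every vertex in the support of $\nu$. The group $\Z/2$ acts on $B(K)$ by exchanging $\mu$ and $\nu$, and on spheres by the antipodal map. Identifying vertices with point masses, we regard ordered edges as points of $B(K)$. A homomorphism $c\colon G\times H\to K$ induces a map
\begin{equation}\label{eq: box}
B(G)\times B(H)\to B(K)\colon\ \big((\mu,\nu),(\mu',\nu')\big)\mapsto\big(c_*(\mu\otimes\mu'),\,c_*(\nu\otimes\nu')\big),
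\end{equation}
which is equivariant for the diagonal action.

\begin{lemma}\label{lem: cycle} If $Z$ is an odd cycle, then there is an equivariant map $S^1\to B(Z)$. If $G$ is a finite connected graph containing an odd cycle, then $B(G)$ is path connected.
\end{lemma}
\begin{proof} Two ordered edges with the same first entry, or the same second entry, are joined by a segment in the box complex. A walk $v_0,v_1,v_2,\ldots$ therefore gives a path through the points
\[ (v_0,v_1),\ (v_2,v_1),\ (v_2,v_3),\ (v_4,v_3),\ \ldots \]
Going once around an odd cycle gives a path from $(v_0,v_1)$ to $(v_1,v_0)$. Together with its image under the involution, this path defines an equivariant map from $S^1$.

Every point of $B(G)$ is joined by a segment to an ordered edge. If $G$ is connected, then a walk joins this ordered edge to $(v_0,v_1)$ or to $(v_1,v_0)$. The second statement follows.
\end{proof}

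\section{Free actions and transfers}
Throughout this section, let $p$ and $q$ be distinct odd primes. Write $U_p\subset\C$ for the group of $p$-th roots of unity, and let $\Gamma=U_p\times U_q$ act coordinatewise on $\C^2$ and on its unit sphere $S^3$. We begin with the construction of Conner and Floyd \cite{CF} and recall its proof.

\begin{lemma}\label{lem: degree zero} There is a smooth $\Gamma$-map $\varphi\colon S^3\to S^3$ of degree zero.
\end{lemma}
\begin{proof} Choose positive integers $a$ and $b$ such that
\[ a\equiv 1 \bmod p,\qquad q\mid a,\qquad b\equiv 1\bmod q,\qquad p\mid b. \]
The map $\psi(z,w)=(z^a,w^b)/|(z^a,w^b)|$ is equivariant, and its degree $ab$ is divisible by $pq=|\Gamma|$.

Choose a small closed ball $D\subset S^3$ whose $\Gamma$-translates are pairwise disjoint. Replace $\psi|_D$ by a map that agrees with it on $\partial D$ and differs from it by the element $-ab/pq$ of $\pi_3(S^3)=\Z$. Make the corresponding change on all translates of $D$, so that the new map is equivariant. Since $\Gamma$ preserves the orientation, every translate changes the degree by $-ab/pq$. The new map thus has degree zero. To make it smooth, approximate it uniformly by a smooth map to $\C^2$, average over $\Gamma$ and normalize.
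\end{proof}

\begin{remark}\rm In the Burnside ring of $\Gamma$, the stable class of $\varphi$ has the form
\[ 1+\alpha[\Gamma/U_q]+\beta[\Gamma/U_p]+\gamma[\Gamma/1]\qquad\mbox{with}\qquad 1+\alpha p+\beta q+\gamma pq=0. \]
So $\varphi$ is the identity corrected by transfers from proper subgroups. It plays the role here that the splitting of the top differential plays in \cite[Section 6]{BDP}. No such correction exists for a $p$-group, since the index of every proper subgroup is then divisible by $p$.
\end{remark}

It will be convenient to describe joins by step functions.

\begin{definition}\rm Let $A$ be a finite group and $m\geq 1$. We denote by $E_m(A)$ the set of functions $x\colon[0,1)\to A\times\{1,\ldots,m\}$ for which there are numbers $0=s_0\leq s_1\leq\ldots\leq s_m=1$ and elements $a_1,\ldots,a_m\in A$ such that $x$ takes the value $(a_i,i)$ on $[s_{i-1},s_i)$. The distance $d(x,x')$ is the measure of the set on which $x$ and $x'$ differ. The group $A$ acts isometrically on $E_m(A)$ by multiplication on the first coordinate.
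\end{definition}

Sending $\sum_i(s_i-s_{i-1})a_i$ to $x$ is a continuous bijection from the $m$-fold join $A\ast\cdots\ast A$ to $E_m(A)$, and hence a homeomorphism. In particular, $E_m(A)$ is $(m-2)$-connected.

For $x\in E_m(U_p)$ and $y\in E_m(U_q)$, let $x\boxtimes y$ be the function that takes the value $((a,b),i+j-1)$ wherever $x$ takes the value $(a,i)$ and $y$ takes the value $(b,j)$. The indices $i$ and $j$ are non-decreasing on $[0,1)$, so both are constant on each level set of $i+j$. We obtain a $\Gamma$-map
\[ \boxtimes\colon E_m(U_p)\times E_m(U_q)\to E_{2m-1}(\Gamma) \]
that satisfies
\begin{equation}\label{eq: boxtimes} d(x\boxtimes y,\,x'\boxtimes y')\leq d(x,x')+d(y,y'). \end{equation}

A null-homotopic equivariant self-map of a sphere can be iterated to map free complexes of any finite dimension to that sphere. This is well known (see for example \cite{Bartsch}, \cite{AKS}). We need a version that keeps track of Lipschitz constants.

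\begin{proposition}\label{prop: compress} There is a constant $L=L(p,q)\geq 1$ such that for every $m\geq1$ there is a $\Gamma$-map $F\colon E_m(\Gamma)\to S^3$ with
\[ |F(z)-F(z')|\leq 2L^m\,d(z,z')\qquad\mbox{for all } z,z'\in E_m(\Gamma). \]
\end{proposition}
\begin{proof} The map $\varphi$ of Lemma \ref{lem: degree zero} is null-homotopic. Choose a point $u_0\in S^3$ and a smooth, non-equivariant homotopy $h\colon S^3\times[0,1]\to S^3$ with $h(u,0)=\varphi(u)$ and $h(u,t)=u_0$ for $t\geq 1/2$.

Let $P=\{re_g\mid r\geq 0,\ g\in\Gamma\}$ be the union of the non-negative coordinate axes of $\R^\Gamma$, equipped with the $\ell^1$-metric. Define $\Phi\colon\C^2\times P\to\C^2$ by $\Phi(0,re_g)=r\,gu_0$ and
\[ \Phi(v,re_g)=(|v|+r)\; g\,h\Big(\frac{g^{-1}v}{|v|},\ \frac{r}{|v|+r}\Big)\qquad\mbox{for } v\neq 0. \]
For $r=0$ the right hand side does not depend on $g$, because $\varphi$ is equivariant. So $\Phi$ is well defined. It is equivariant and satisfies $|\Phi(v,\xi)|=|v|+\|\xi\|_1$.

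For fixed $g$, regard $\Phi$ as a function on the convex set $\C^2\times[0,\infty)$. It is smooth where $v\neq0$, and it equals $(|v|+r)gu_0$ where $r\geq|v|$. Hence it is locally Lipschitz away from the origin. It is also positively homogeneous of degree one, and therefore Lipschitz. Since the metric on $P$ is its path metric, there is an $L\geq 1$ such that
\[ |\Phi(v,\xi)-\Phi(v',\xi')|\leq L\big(|v-v'|+\|\xi-\xi'\|_1\big) \]
on all of $\C^2\times P$.

For $z\in E_m(\Gamma)$, let $\xi_i(z)\in P$ be the vector whose $g$-coordinate is the measure of $z^{-1}(g,i)$. Then
\[ \sum_{i=1}^m\|\xi_i(z)\|_1=1\qquad\mbox{and}\qquad\sum_{i=1}^m\|\xi_i(z)-\xi_i(z')\|_1\leq 2d(z,z'). \]
Put $F_0=0$ and $F_i(z)=\Phi(F_{i-1}(z),\xi_i(z))$. By induction, $F_i$ is equivariant and satisfies
\[ |F_i(z)|=\sum_{j\leq i}\|\xi_j(z)\|_1,\qquad |F_i(z)-F_i(z')|\leq L^i\sum_{j\leq i}\|\xi_j(z)-\xi_j(z')\|_1. \]
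The map $F=F_m$ has the required properties.
\end{proof}

\section{Products versus factors}
For an odd prime $p$, put $\zeta_p=-e^{\pi i/p}$. This is a generator of $U_p$ close to $-1$. More precisely,
\begin{equation}\label{eq: zeta} |1+\zeta_p^{\pm1}|<\pi/p. \end{equation}

\begin{definition}\rm Let $m\geq 2$ and $M>2m$ be integers, and put $\eta=m/M$. The vertices of the graph $G(p,m,M)$ are the elements of $E_m(U_p)$ whose break points $s_i$ are all multiples of $1/M$. Two vertices $x$ and $x'$ are adjacent if
\[ d(\zeta_px,x')<2\eta\qquad\mbox{or}\qquad d(\zeta_p^{-1}x,x')<2\eta. \]
\end{definition}

The relation is symmetric because $U_p$ acts by isometries. There are no loops, since $d(\zeta_p^{\pm1}x,x)=1>2\eta$. The number of vertices is at most $(p(M+1))^m$.

\begin{theorem}\label{th: five} For every odd prime $p$, one has
\[ \chi(G(p,m,M))\geq\frac{m}{p-1}. \]
If $p,q\geq 13$ are distinct primes and $M\geq 32\,m\,L(p,q)^{2m-1}$, then
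\[ \chi\big(G(p,m,M)\times G(q,m,M)\big)\leq 5. \]
\end{theorem}

To deduce Theorem \ref{intro: five}, fix primes $13\leq p_1<\ldots<p_k$ and let $L$ be the largest of the constants $L(p_i,p_j)$. Put $m=np_k$, $M=\lceil 32mL^{2m-1}\rceil$ and $G_i=G(p_i,m,M)$. Both $m$ and $\log M$ are $O(n)$, so $G_i$ has $2^{O(n^2)}$ vertices. We now prove the two inequalities in turn.

\subsection{The proof of $\geq$}
Suppose that $G(p,m,M)$ has a proper colouring with $c$ colours. Let $O_i\subset E_m(U_p)$ be the open set of points at distance less than $\eta$ from a vertex of colour $i$. Rounding the break points of an element of $E_m(U_p)$ down to multiples of $1/M$ moves it by at most $(m-1)/M<\eta$. So the sets $O_1,\ldots,O_c$ cover $E_m(U_p)$.

No $O_i$ contains both $x$ and $\zeta_px$. Otherwise there would be vertices $v,v'$ of colour $i$ with $d(v,x)<\eta$ and $d(v',\zeta_px)<\eta$, and these would be adjacent. Let $\lambda\colon E_m(U_p)\to\R^c$ be given by a partition of unity subordinate to the cover. It follows that $\lambda(x)\neq\lambda(\zeta_px)$ for every $x$.

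Consider the equivariant map that sends $x$ to the function $g\mapsto\lambda(gx)$ from $U_p$ to $\R^c$. None of its values is a constant function. Projecting to the orthogonal complement of the constant functions and normalizing, we obtain an equivariant map
\[ E_m(U_p)\to S^{c(p-1)-1}. \]
The action on this sphere is free because $p$ is prime. As $E_m(U_p)$ is $(m-2)$-connected, Theorem \ref{th: dold} gives $c(p-1)-1\geq m-1$.

\subsection{The proof of $\leq$}
Let $F\colon E_{2m-1}(\Gamma)\to S^3$ be the map of Proposition \ref{prop: compress}, and send a vertex $(x,y)$ of the product to $F(x\boxtimes y)$. Suppose that $(x,y)$ and $(x',y')$ are adjacent, and denote their images by $u$ and $u'$. By (\ref{eq: boxtimes}), one of the four elements $g=(\zeta_p^{\pm1},\zeta_q^{\pm1})$ of $\Gamma$ satisfies
\[ d\big(g(x\boxtimes y),\,x'\boxtimes y'\big)<4\eta. \]
Hence $|u'-gu|\leq 8L(p,q)^{2m-1}\eta\leq 1/4$. By (\ref{eq: zeta}), we also have $|gu+u|<\pi/13<1/4$. Therefore $|u+u'|<1/2$. We have constructed a homomorphism from the product to $\Bor(3,1/2)$, which is $5$-colourable by Lemma \ref{lem: borsuk}. \qed

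\begin{remark}\rm\label{rem: size} Zhu \cite{ZhuFrac} proved that the fractional chromatic number satisfies $\chi_f(G\times H)=\min\{\chi_f(G),\chi_f(H)\}$. By \cite{Lovasz}, a graph on $v$ vertices satisfies $\chi\leq(1+\ln v)\chi_f$. So if $\chi(G),\chi(H)\geq n$ and $\chi(G\times H)\leq 5$, then one of the factors has at least $e^{n/5-1}$ vertices.
\end{remark}

\section{Four colours and other targets}
In this section we compress products into $S^2$ instead of $S^3$. One factor will be a Borsuk graph and the other a shift graph in the sense of Erd\H{o}s and Hajnal \cite{EH}.

For $N>m$, the \emph{shift graph} $\Sh(m,N)$ has as vertices the increasing $m$-tuples in $\{1,\ldots,N\}$. For every increasing $(m+1)$-tuple $t_1<\ldots<t_{m+1}$, it has an edge joining $(t_1,\ldots,t_m)$ to $(t_2,\ldots,t_{m+1})$. If the number of colours is fixed and $N$ is large, then by Ramsey's theorem every colouring of the vertices has a monochromatic edge. Hence, for each fixed $m$,
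\begin{equation}\label{eq: shift} \chi(\Sh(m,N))\to\infty\qquad\mbox{as } N\to\infty. \end{equation}

We will view a point of $S^d$ as a polynomial and read off its signs along a tuple. Where the sign is constant, it selects a pole of $S^2$. Elsewhere we also need a longitude, and we obtain it from the waiting time until the next stretch of constant sign. The continuous waiting time $\rho$ below is modelled on the one in Lindenstrauss's version of the Rokhlin lemma \cite{Lindenstrauss}.

\begin{proposition}\label{prop: shift} For all $d\geq 1$ and $0<\delta\leq 2$ there is an integer $m$ with the following property. For every $N>m$ there are an $\varepsilon>0$ and a homomorphism
\[ \Bor(d,\varepsilon)\times\Sh(m,N)\to\Bor(2,\delta). \]
\end{proposition}
\begin{proof} Choose an integer $R\geq 8$ with $2\pi/R\leq\delta/2$, and put
\[ \ell=2dR+1,\qquad m=\ell+R-1=(2d+1)R. \]
Fix $N>m$. Identify $x\in S^d$ with the non-zero polynomial $x(t)=x_0+x_1t+\ldots+x_dt^d$. For each $(d+1)$-element subset $J$ of $\{1,\ldots,N\}$, the function $x\mapsto\max_{t\in J}|x(t)|$ is continuous and positive on $S^d$. Let $\tau>0$ be a common lower bound for these finitely many functions. Then for every $x\in S^d$, at most $d$ elements $t\in\{1,\ldots,N\}$ satisfy $|x(t)|<\tau$.

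Let $\kappa(s)=\max\{-1,\min\{1,s\}\}$. For $x\in S^d$ and a vertex $y=(t_1,\ldots,t_m)$ of $\Sh(m,N)$, define
\[ a_i(x,y)=\frac1R\sum_{j=i}^{i+R-1}\kappa\big(x(t_j)/\tau\big)\in[-1,1],\qquad b_i(x,y)=\min\big\{1,\ 4(1-|a_i(x,y)|)\big\} \]
for $1\leq i\leq\ell$. These functions are continuous in $x$. The $a_i$ are odd in $x$ and the $b_i$ are even. We claim that
\begin{equation}\label{eq: vanish} b_1(x,y)\,b_2(x,y)\cdots b_\ell(x,y)=0\qquad\mbox{for all } x \mbox{ and } y. \end{equation}
Indeed, the $2d+1$ intervals $[t_i,t_{i+R-1}]$ with $i=1,R+1,\ldots,2dR+1$ are pairwise disjoint. At most $d$ of them contain a root of $x$, and at most $d$ of them contain some $t_j$ with $|x(t_j)|<\tau$. For any remaining interval, the terms of $a_i$ are all equal to $1$ or all equal to $-1$, so that $b_i=0$. This proves the claim.

Put $\theta(a)=\frac{\pi}{2}\kappa(2a)$, and define
\begin{align*}
\rho(x,y)&=\sum_{j=1}^{\ell}b_1(x,y)\cdots b_j(x,y),\\
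\Psi(x,y)&=\Big(e^{\pi i\rho(x,y)}\cos\theta(a_1(x,y)),\ \sin\theta(a_1(x,y))\Big)\in S^2\subset\C\times\R.
\end{align*}

Consider an edge of $\Sh(m,N)$ with end points $y=(t_1,\ldots,t_m)$ and $y'=(t_2,\ldots,t_{m+1})$. Write $a_i$, $b_i$ and $\rho$ for the values at $(x,y)$, and put $\rho'=\rho(-x,y')$. For $i<\ell$, one has $a_i(-x,y')=-a_{i+1}$ and $b_i(-x,y')=b_{i+1}$. The last term in the sum defining $\rho'$ vanishes by (\ref{eq: vanish}). Hence $\rho'=\sum_{j=2}^{\ell}b_2\cdots b_j$, and so
\begin{equation}\label{eq: rho} \rho=b_1(1+\rho'). \end{equation}
Moreover,
\[ \Psi(-x,y')=\big(e^{\pi i\rho'}\cos\theta(a_2),\ -\sin\theta(a_2)\big)\qquad\mbox{and}\qquad|a_1-a_2|\leq 2/R\leq 1/4. \]

If $|a_1|>3/4$, then $a_2$ has the same sign as $a_1$ and $|a_2|>1/2$. In this case $\Psi(x,y)$ and $\Psi(-x,y')$ are opposite poles. If $|a_1|\leq 3/4$, then $b_1=1$, and (\ref{eq: rho}) gives $e^{\pi i\rho'}=-e^{\pi i\rho}$. In this case
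\[ \Psi(x,y)+\Psi(-x,y')=\Big(e^{\pi i\rho}\big(\cos\theta(a_1)-\cos\theta(a_2)\big),\ \sin\theta(a_1)-\sin\theta(a_2)\Big), \]
which has norm at most $|\theta(a_1)-\theta(a_2)|\leq\pi|a_1-a_2|\leq 2\pi/R$. So in both cases
\begin{equation}\label{eq: almost} |\Psi(x,y)+\Psi(-x,y')|\leq\delta/2. \end{equation}

Finally, the finitely many maps $\Psi(-,y')$ are uniformly continuous on $S^d$. Choose $0<\varepsilon\leq 2$ such that $|x+x'|<\varepsilon$ implies $|\Psi(x',y')-\Psi(-x,y')|<\delta/2$ for every vertex $y'$. After ordering its end points suitably, every edge of the product joins $(x,y)$ to $(x',y')$, with $|x+x'|<\varepsilon$ and with $y,y'$ as above. By (\ref{eq: almost}), we get $|\Psi(x,y)+\Psi(x',y')|<\delta$. Thus $\Psi$ is the required homomorphism.
\end{proof}

\begin{remark}\rm The order of the choices matters: $m$ does not depend on $N$, but $\varepsilon$ must. Indeed, suppose that $G\times H$ is $c$-coloured and $\chi(H)>c^{|V(G)|}$. Then two adjacent vertices of $H$ induce the same function on $V(G)$, and this function is a proper $c$-colouring of $G$.
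\end{remark}

We now prove Theorem \ref{intro: targets}. The implication from (2) to (3) follows the method of El-Zahar and Sauer \cite{ES}, in the topological form given to it by Wrochna \cite{WrochnaSq}. The implication from (3) to (4) is known (see \cite{ST}).

\begin{theorem}\label{th: targets} Let $K$ be a finite graph with $r$ vertices. The following are equivalent.
\begin{itemize}
\item[(1)] For every $n$ there are finite graphs $G,H$ of chromatic number at least $n$ and a homomorphism $G\times H\to K$.
\item[(2)] There are finite graphs $G,H$ of chromatic number greater than $2r^2$ and a homomorphism $G\times H\to K$.
\item[(3)] There is a $\Z/2$-equivariant map $S^2\to B(K)$.
\item[(4)] There is a homomorphism $\Bor(2,\delta)\to K$ for some $\delta>0$.
\end{itemize}
\end{theorem}
\begin{proof} Clearly (1) implies (2). Assume (2), and let $c\colon G\times H\to K$ be a homomorphism. Passing to components, we may assume that $G$ and $H$ are connected. Fix an edge $hh'$ of $H$, and partition $V(G)$ into at most $r^2$ classes according to the pair $(c(g,h),c(g,h'))$. Since $\chi(G)>2r^2$, one of the classes contains an odd cycle $Z$. Exchanging the roles of the factors, we find an odd cycle $Z'$ in $H$ in the same way. Lemma \ref{lem: cycle} and (\ref{eq: box}) give an equivariant map
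\[ T\colon S^1\times S^1\to B(Z)\times B(Z')\subset B(G)\times B(H)\to B(K). \]
By the choice of $Z$, the map (\ref{eq: box}) is constant on $B(Z)\times\{(h,h')\}$. Since $B(H)$ is path connected, $T$ is null-homotopic on the first circle factor. By symmetry it is null-homotopic on the second, so $T$ is trivial on fundamental groups. Its restriction to the diagonal is therefore an equivariant null-homotopic map $S^1\to B(K)$. Extend this map over the upper hemisphere of $S^2$, and then over the lower hemisphere by equivariance. This proves (3).

Next, assume (3). The equivariant map has the form $x\mapsto(\mu_x,\mu_{-x})$. Choose $0<\delta\leq2$ such that $|x+x'|<\delta$ implies $|\mu_{x'}(v)-\mu_{-x}(v)|<1/r$ for all $v\in V(K)$. For each $x\in S^2$, choose a vertex $c(x)$ with $\mu_x(c(x))\geq 1/r$. If $|x+x'|<\delta$, then $c(x')$ lies in the support of $\mu_{-x}$ and is hence adjacent to $c(x)$. This proves (4).

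Finally, assume (4) and let $n\geq 1$. Take $d=n$, and let $m$ be the integer that Proposition \ref{prop: shift} provides for $d$ and $\delta$. By (\ref{eq: shift}) there is an $N>m$ such that $H=\Sh(m,N)$ has chromatic number at least $n$. Let $\varepsilon$ be given by the proposition for this $N$. By Lemma \ref{lem: borsuk}, the graph $\Bor(d,\varepsilon)$ has a finite subgraph $G$ with $\chi(G)\geq n$. The composite $G\times H\to\Bor(2,\delta)\to K$ proves (1).
\end{proof}

\begin{theorem}\label{th: four} For every $n\geq 1$, one has $f(n)=\min\{n,4\}$.
\end{theorem}
\begin{proof} By Lemma \ref{lem: borsuk} there is a homomorphism $\Bor(2,2/3)\to K_4$. So Theorem \ref{th: targets} gives $f(n)\leq 4$ for all $n$, and clearly $f(n)\leq n$. Conversely, a product of two graphs with edges has an edge, and a product of two non-bipartite graphs contains an odd closed walk. By the theorem of El-Zahar and Sauer \cite{ES}, a product of two graphs that are not $3$-colourable is not $3$-colourable. Hence $f(n)\geq\min\{n,4\}$.
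\end{proof}

\section{An example}
Let $b\geq1$ and $a\geq 2b$. The \emph{Kneser graph} $\KG(a,b)$ has as vertices the $b$-element subsets of $\{1,\ldots,a\}$, two of which are adjacent when they are disjoint. The case $b=1$ of the following statement concerns complete graphs and was already known (see \cite{ES}, \cite{WrochnaSmall}, \cite{Tardif5}).

\begin{proposition} The graph $\KG(a,b)$ is multiplicative if and only if $a\leq 2b+1$.
\end{proposition}
\begin{proof} If $a\leq 2b+1$, then two distinct vertices have at most one common neighbour. So $\KG(a,b)$ has no $4$-cycle, and Wrochna \cite{WrochnaSq} proved that all such graphs are multiplicative.

Now let $a\geq 2b+2$. We argue as in B\'ar\'any's proof of Kneser's conjecture. By Gale's lemma (see \cite[Section 3.5]{Matousek}), there are points $v_1,\ldots,v_{2b+2}\in S^2$ such that every open hemisphere contains at least $b$ of them. The $b$-th largest of the numbers $\langle x,v_i\rangle$ is thus a positive continuous function of $x\in S^2$. Let $\delta>0$ be its minimum, and assign to each $x$ a set of $b$ indices $i$ with $\langle x,v_i\rangle\geq\delta$. If the sets assigned to $x$ and $x'$ meet, then $|x+x'|\geq 2\delta$. We obtain a homomorphism $\Bor(2,\delta)\to\KG(a,b)$.

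By Theorem \ref{th: targets}, there are finite graphs $G$ and $H$ whose chromatic numbers exceed that of $\KG(a,b)$ and whose product maps to $\KG(a,b)$. Neither factor maps to $\KG(a,b)$, so this graph is not multiplicative.
\end{proof}

\end{document}
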